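\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}

\begin{document}

\title{Primitive Divisors in Orbits of Latt\`es Maps}
\author{Claude}
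\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Latt\`es map over a number field, let $x_{0}$ have infinite orbit
under $f$ and let $g$ be any non-constant rational function. We show that
$g(f^{n}(x_{0}))$ has a primitive divisor for all large $n$. For $g(x)=x-\gamma$
and general $\gamma$, this was known under the $abc$ conjecture. The main step
is to gain an arbitrarily small factor in the bound for linear forms in two
$\fm$-adic elliptic logarithms.
\end{abstract}

\maketitle

\section{Introduction}

Let $(u_{n})_{n \geq 0}$ be a sequence in a number field $K$. A prime ideal $\fp$
is a {\it primitive divisor} of $u_{n}$ if $\ord_{\fp}(u_{n})>0$ and
$\ord_{\fp}(u_{m}) \leq 0$ for all $m<n$. We allow finitely many terms to be $0$
or $\infty$, and disregard them. Zsigmondy~\cite{Zsigmondy} proved that such
divisors exist for all late terms of $a^{n}-b^{n}$, and Bilu, Hanrot and
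Voutier~\cite{BHV} settled the case of Lucas and Lehmer sequences. For the
denominators $B_{n}$ of $x(nP)$, where $P$ is a non-torsion point on an elliptic
curve, the analogue of Zsigmondy's theorem is due to Silverman~\cite{Silv-W} over
$\bQ$ and to Cheon and Hahn~\cite{CH} in general. Uniform versions for certain
points on the curves $y^{2}=x^{3}+ax$ were found by Everest, Mclaren and
Ward~\cite{EMW}, Ingram~\cite{Ingram} and Voutier and Yabuta~\cite{VY}.

These proofs rest on a law of repetition, such as
$\ord_{p}(B_{kn})=\ord_{p}(B_{n})+2\ord_{p}(k)$ for $p \mid B_{n}$. It prevents a
prime that has already appeared from returning with a very large exponent. In
arithmetic dynamics one studies $u_{n}=f^{n}(x_{0})-\gamma$, where $f \in K(x)$
has degree at least $2$, the point $x_{0}$ has infinite orbit and $\gamma \in K$
has infinite backward orbit. A law of repetition is available here when $\gamma$
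is periodic.

\begin{theorem}[Ingram, Silverman~\cite{IS}]
If $\gamma$ is periodic under $f$, then $f^{n}(x_{0})-\gamma$ has a primitive
divisor for all large $n$.
\end{theorem}

For general $\gamma$ there is no such law, and the exponents have been controlled
only conditionally.

\begin{theorem}[Gratton, Nguyen, Tucker~\cite{GNT}]
\label{thm:GNT}
Assume the $abc$ conjecture for $K$. If $\gamma$ is not in the orbit of $x_{0}$,
then $f^{n}(x_{0})-\gamma$ has a primitive divisor for all large $n$.
\end{theorem}

The same difficulty occurs for the denominators of $nP+Q$.
Verzobio~\cite{Verzobio} found primitive divisors when $P$ and $Q$ are dependent
over the endomorphism ring, and left the independent case open.

A map $f$ of degree at least $2$ is a {\it Latt\`es map} if
$\pi \circ \varphi=f \circ \pi$ for an elliptic curve $E$ and non-constant
morphisms $\varphi: E \to E$ and $\pi: E \to \bP^{1}$, all defined over $\Kb$. An
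example is $(x^{2}-a)^{2}/(4x^{3}+4ax)$, which comes from doubling on
$y^{2}=x^{3}+ax$. We remove the $abc$ conjecture from Theorem~\ref{thm:GNT} for
every Latt\`es map, and we allow any rational function in place of $x-\gamma$.

\begin{theorem}
\label{thm:main}
Let $f \in K(x)$ be a Latt\`es map, let $x_{0} \in \bP^{1}(K)$ have infinite orbit
and let $g \in K(x)$ be non-constant. Then $g(f^{n}(x_{0}))$ has a primitive
divisor for all large $n$.
\end{theorem}

From now on, $E: y^{2}=x^{3}+a_{4}x+a_{6}$ is an elliptic curve with coefficients
in the ring of integers $O_{K}$ and with discriminant $\Delta$. We assume that
its endomorphism ring $\cO$ is defined over $K$, and write $|a|^{2}=\deg a$ for
$a \in \cO$. A prime is {\it good} if it does not divide $\Delta$. For a good
prime $\fp$ and $R \in E(K)$, put
$\ord_{\fp}(R)=\max\{0,-\frac{1}{2}\ord_{\fp}x(R)\}$, with $\ord_{\fp}(O)=\infty$.
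A product $\fm$ of good primes {\it divides} $R$ if
$\ord_{\fp}(R) \geq \ord_{\fp}(\fm)$ for all $\fp \mid \fm$. The points divisible
by $\fm$ form an $\cO$-module. We put $w(\fm)=\log \Nm\fm/[K:\bQ]$, and $\hh$
denotes the canonical height.

\begin{theorem}
\label{thm:shift}
Let $P,Q \in E(K)$ be linearly independent over $\bZ$ and let $A>0$. If $n$ is
large enough and $M \subset \{0,\ldots,n-1\}$ has at most $A\log n$ elements, then
some good prime divides $nP+Q$ but none of the points $mP+Q$ with $m \in M$.
\end{theorem}

In particular, the denominators of $a_{n}P+Q$ have primitive divisors for all
large $n$ whenever $(a_{n})$ is increasing and grows at least exponentially.

In both theorems, the following estimate replaces the law of repetition.

\begin{theorem}
\label{thm:logs}
For each $0<\varepsilon<1$ there is a number $c=c(E,K,\varepsilon)$ with the
following property. Let $R_{1},R_{2} \in E(K)$ and let $b_{1},b_{2} \in \cO$
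generate the unit ideal. Put
\begin{equation}
\label{eq:XH}
R=b_{1}R_{1}+b_{2}R_{2}, \quad X=\hh(R_{1})\hh(R_{2}), \quad
H=\max_{j}\hh(b_{j}R_{j}),
\end{equation}
and suppose that $\varepsilon X \leq H \leq X/\varepsilon$. Let $\fm$ divide
$R_{1}$ and $R_{2}$, with $c \leq w(\fm) \leq \sqrt{X}/c$. If $\fm^{e}$ divides
$R$, then
$$
e \leq \varepsilon X/w(\fm)^{2}.
$$
\end{theorem}

\begin{remark}
The quantity $X/w(\fm)^{2}$ is the usual main term in the theory of linear forms
in two logarithms. See \cite{Bugeaud} for the multiplicative group, and \cite{RU}
for earlier work on $p$-adic elliptic logarithms. What is new is the factor
$\varepsilon$, and our proof needs it. If $d=\deg f$, then the $n$-th term has
height of order $d^{n}$. Without $\varepsilon$, each of the $n$ earlier terms
could account for a part of order $d^{n}/n$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:logs} can be regarded as a weighted form of Silverman's gcd
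conjecture~\cite{Silv-G}, which concerns the case $e=1$ and was recently proved in
\cite{GCD}. We do not use that result. Our proof follows the method of
Vojta~\cite{Vojta} and Faltings~\cite{Faltings}. Lemma~\ref{lem:product} adapts
Faltings' product theorem to derivatives of very unequal weights, taken along and
across a subgroup of large degree. Expanding in the parameter of the formal group
is an idea of Chudnovsky (see \cite{DH}), and Proposition~\ref{prop:crude} uses
Laurent's interpolation determinants~\cite{Laurent}.
\end{remark}

\begin{remark}
Our three theorems are ineffective. The proofs need the group law, so they do not
cover general rational maps. We also do not prove Theorem~\ref{thm:shift} with
$M=\{0,\ldots,n-1\}$.
\end{remark}

Section~2 collects facts about heights and derivatives on powers of $E$. In
Section~3, we show that a form of small height cannot vanish to high order at
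certain points. Section~4 contains the upper bounds for exponents, including the
proof of Theorem~\ref{thm:logs}. We deduce Theorems~\ref{thm:main} and
\ref{thm:shift} in Section~5.

\section{Heights and Derivatives on Powers of $E$}

We write $h$ for the absolute logarithmic height of a projective point, and
normalise $\hh$ so that $\hh(R)=\frac{1}{2}h(x(R))+O(1)$. For
$R \in E(\Kb) \subset \bP^{2}$, we then have $h(R)=3\hh(R)+O(1)$.

A {\it form} on $E^{\nu} \subset (\bP^{2})^{\nu}$ is a multihomogeneous
polynomial, and its height is that of its vector of coefficients. Let $\ell_{j}$
be the pullback of the hyperplane bundle from the $j$-th factor. For positive
integers $D_{j}$, the space of sections of $\sum D_{j}\ell_{j}$ has dimension
$\prod 3D_{j}$, and it has a basis of monomials of multidegree $(D_{j})$. In this
section, implied constants depend only on $E$, $K$ and $\nu$.

\begin{lemma}
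\label{lem:siegel}
Let $S$ be a finite set of primes containing the divisors of $\Delta$. For
$R \in E(K) \setminus \{O\}$, the sum $\sum_{\fp \notin S}\ord_{\fp}(R)w(\fp)$ is
at most $\hh(R)+O(1)$. It is asymptotic to $\hh(R)$ as $\hh(R) \to \infty$.
\end{lemma}

\begin{proof}
The first claim follows from the definition of the height. The second is Siegel's
theorem \cite[Theorem~IX.3.1]{AEC}.
\end{proof}

\begin{lemma}
\label{lem:BV}
Let $W \subset K^{N}$ be a subspace of dimension at least $N/2$, cut out over $\Kb$
by linear forms of height at most $\eta$. Then $W$ contains a non-zero vector of
height at most $\eta+\log N+O(1)$.
\end{lemma}

\begin{proof}
The height of $W$ is at most $(\eta+\log N)\codim W$. By \cite{BV}, some non-zero
vector of $W$ has height at most $h(W)/\dim W+O(1)$.
\end{proof}

Let $V \subset E^{\nu}$ be an irreducible subvariety of codimension
$\kappa \geq 1$ over $\Kb$, and let $J \subset \{1,\ldots,\nu\}$. If $\#J=\kappa$,
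put $\deg_{J}V=(V \cdot \prod_{j \notin J}\ell_{j})$. This integer is positive
when $V$ maps onto the product of the factors outside $J$. If $\#J=\kappa-1$, let
$\hh_{J}(V)$ be the height of $V$ with respect to the $\ell_{j}$, $j \notin J$,
with their canonical adelic metrics \cite{Zhang}. If $V$ is defined by
$x_{j}=y_{j}$ for $j \in J_{0}$, and $k \in J_{0}$, then
\begin{equation}
\label{eq:coord}
\hh_{J_{0} \setminus \{k\}}(V)=3^{\dim V+1}\,\hh(y_{k}).
\end{equation}

\begin{lemma}
\label{lem:bezout}
Consider $M$ forms of multidegree $(D_{j})$ whose coefficients, taken together,
have height at most $\eta$. Let $V$ be a component of their common zero scheme, of
codimension $\kappa \geq 1$, and let $\mu$ be the length of this scheme along $V$.
For $\#J=\kappa$ and $\#J=\kappa-1$, respectively, we have
$$
\mu\deg_{J}V \ll \prod_{j \in J}D_{j}, \qquad
\mu\,\hh_{J}(V) \ll \Big(\eta+\log M+\sum_{j}D_{j}\Big)\prod_{j \in J}D_{j}.
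$$
\end{lemma}

\begin{proof}
We follow \cite[Sections~2 and 3]{Faltings}. Put $L=\sum D_{j}\ell_{j}$ and
$C_{0}=E^{\nu}$. For $1 \leq k \leq \kappa$, choose a linear combination $F_{k}$
of the forms that vanishes on no component of $C_{k-1}$. Let $C_{k}$ be the part
of the cycle $C_{k-1} \cdot \operatorname{div}F_{k}$ whose components contain $V$.
The choice is possible because every component of $C_{k-1}$ contains $V$ strictly.
There are $O((\sum D_{j})^{\nu})$ components, so we may use integer coefficients of
this size. The $F_{k}$ form a regular sequence at the generic point of $V$. Hence
$C_{\kappa}=\mu'V$ with $\mu' \geq \mu$. The first bound follows because the
$\ell_{j}$ are nef.

The weighted sum, over all places, of the logarithms of the canonical supremum
norms of $F_{k}$ is at most $\eta'=\eta+\log M+O(\sum D_{j})$. Canonical heights
of effective cycles are non-negative, and those of $E^{\nu}$ vanish \cite{Zhang}.
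By the induction formula for heights \cite{CLT}, cutting by $F_{k}$ instead of
intersecting with $L$ raises a height by at most $\eta'$ times the corresponding
degree. Therefore
$\mu'\hh_{J}(V) \leq \kappa\eta'(L^{\kappa-1} \cdot \prod_{j \notin J}\ell_{j})$,
which gives the second bound.
\end{proof}

Let $t=-x/y$ be the parameter of the formal group of $E$, with group law $\oplus$
and logarithm $z=t+\cdots$. Let $\gamma=(a_{jl}) \in \GL_{\nu}(\cO)$. For
$t=(t_{1},\ldots,t_{\nu})$, let $\gamma(t)$ be the formal point of $E^{\nu}$ with
$j$-th coordinate $\sum_{l}[a_{jl}](t_{l})$. Let $\partial_{l}$ be the invariant
derivation given by the $l$-th column of $\gamma$.

Near a point $y$, a form $F$ of multidegree $(D_{j})$ has a local equation
$f=F/\prod W_{j}^{D_{j}}$, where $W_{j}$ is a homogeneous coordinate that is
non-zero at $y_{j}$. We have
$$
f(y+\gamma(t))=\sum_{\tau}\partial^{\tau}f(y)\,z^{\tau}/\tau!.
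$$
Order multi-indices componentwise. The minimal exponents occurring in this series
are the same in the variables $t$ as in the variables $z$. They do not change if
the series is multiplied by a unit.

Fix a complete system of addition laws of bidegree $(2,2)$ on $E$, with
coefficients in $O_{K}$ (see \cite{BL}). Let $\|F\|_{v}$ be the maximum of the
absolute values of the coefficients of $F$ if $v$ is finite, and their sum if $v$
is infinite. Put $n_{v}=[K_{v}:\bQ_{v}]/[K:\bQ]$. Given real numbers
$T_{l} \geq 1$, put
\begin{equation}
\label{eq:cost}
Q_{l}=\sum_{j}D_{j}|a_{jl}|^{2}, \qquad
\cC=\sum_{j}D_{j}+\sum_{l}T_{l}\log\Big(2+\frac{Q_{l}}{T_{l}}\Big).
\end{equation}

\begin{lemma}
\label{lem:deriv}
Fix $\gamma$, $(D_{j})$ and $y \in E^{\nu}(K)$. There are $K$-linear maps
$F \mapsto F^{[\tau]}$, from forms of multidegree $(D_{j})$ to forms of
multidegree $(2D_{j})$, with the following properties.

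\noindent
{\rm (a)} For $x$ near $y$, we have
$\sum_{\tau}F^{[\tau]}(x)t^{\tau}=\lambda(x,t)f(x+\gamma(t))$. Here $\lambda$ is a
power series in $t$ whose coefficients are forms in $x$. It is independent of $F$,
and $\lambda(y,0) \neq 0$.

\noindent
{\rm (b)} There are numbers $C_{v} \geq 1$, equal to $1$ at good primes, with
$\sum n_{v}\log C_{v} \ll \cC$, such that $\|F^{[\tau]}\|_{v} \leq C_{v}\|F\|_{v}$
whenever $\tau_{l} \leq T_{l}$ for all $l$.

\noindent
{\rm (c)} Let $\fp$ be good and suppose that $y=y^{*}+\gamma(\eta)$, where
$\ord_{\fp}(\eta_{l})>0$ for all $l$. Give each $y_{j}$ coprime $\fp$-integral
coordinates and choose $W_{j}$ to be a unit there. If $F$ is $\fp$-integral, then
so are $\lambda(y,t)$ and $f^{*}(t)=f(y^{*}+\gamma(t))$, and
$$
\sum_{\tau}F^{[\tau]}(y)t^{\tau}=\lambda(y,t)f^{*}(\eta \oplus t).
$$
The coefficient of $t_{l}^{a}$ in $(\eta_{l} \oplus t_{l})^{k}$ has order at least
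$\max\{0,k-a\}\ord_{\fp}(\eta_{l})$.
\end{lemma}

\begin{proof}
Let $\vartheta=-\sigma^{3} \cdot (\wp,\wp'/2,1)$, in terms of the Weierstrass
functions of $E$. Its middle coordinate $\vartheta_{2}$ is even and
$\vartheta(0)=(0,1,0)$. For $m \in \bZ$, put
$\Theta_{m}(t)=\vartheta(mz)/\vartheta_{2}(z)^{m^{2}}$. This triple gives
coordinates for $[m](t)$. For $m \neq 0$, it equals
$\pm y^{-m^{2}}(\phi_{m}\psi_{m},\omega_{m},\psi_{m}^{3})$ in terms of the division
polynomials \cite[Exercise~3.7]{AEC}. So it lies in $O_{K}[[t]]^{3}$. At each
infinite place, $\log|\vartheta(z)| \leq O(1+|z|^{2})$ for all $z$, and
$\log|\vartheta_{2}(z)|=O(|z|^{2})$ near $0$. Hence
$\log|\Theta_{m}(t)| \leq O(1+m^{2}|t|^{2})$ on a disc independent of $m$.

Write $\cO=\bZ+\bZ\xi$, with $\xi=0$ if $\cO=\bZ$. The series $[\xi](t)$ is
algebraic and is integral at good primes. By Eisenstein's theorem, it lies in
$O_{K}[[t/\Delta_{0}]]$ for some power $\Delta_{0}$ of $\Delta$. Write each
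$a_{jl}$ as $m+n\xi$ with $m^{2}+n^{2} \ll |a_{jl}|^{2}$. For fixed $j$, combine
the corresponding $2\nu$ triples $\Theta_{m}(t_{l})$ and $\Theta_{n}([\xi](t_{l}))$
by an addition law valid at $(O,O)$. We obtain coordinates $\Theta^{(j)}(t)$ for
the $j$-th component of $\gamma(t)$. They lie in $O_{K}[[t/\Delta_{0}]]$, are not
all zero at $t=0$, and satisfy
$$
\log|\Theta^{(j)}(t)| \leq O\Big(1+\sum_{l}|a_{jl}|^{2}|t_{l}|^{2}\Big)
\qquad (|t_{l}| \leq \rho)
$$
at the infinite places, for a fixed $\rho \in (0,1)$.

Choose addition laws $\Phi_{j}$ valid at $(y_{j},O)$ and define
$$
\sum_{\tau}F^{[\tau]}(x)t^{\tau}
=F\big(\Phi_{1}(x_{1},\Theta^{(1)}(t)),\ldots,
\Phi_{\nu}(x_{\nu},\Theta^{(\nu)}(t))\big).
$$
Then (a) holds with $\lambda=\prod W_{j}(\Phi_{j}(x_{j},\Theta^{(j)}(t)))^{D_{j}}$.
Part~(c) follows because $E$ has good reduction at $\fp$ and
$\eta_{l} \oplus t_{l}$ lies in the ideal $(\eta_{l},t_{l})$. In (b), take
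$C_{v}=|\Delta_{0}|_{v}^{-\sum T_{l}}$ at the finite places. At the infinite
places, apply Cauchy's inequality on the circles
$|t_{l}|^{2}=\rho^{2}T_{l}/(T_{l}+Q_{l})$, on which $Q_{l}|t_{l}|^{2} \leq T_{l}$.
\end{proof}

\begin{lemma}
\label{lem:philippon}
Let $\partial \neq 0$ be an invariant derivation of $E^{2}$, let
$y \in E^{2}(K)$ and let $T,L \geq 1$ be integers. Let $F$ be a form of bidegree
$(D_{1},D_{2})$, not zero on $E^{2}$, such that $\partial^{\tau}f(ky)=0$ for
$0 \leq \tau \leq 2T$ and $0 \leq k \leq 2L$. Then some connected algebraic
subgroup $Y \neq E^{2}$ satisfies
$$
(T+1)^{\iota} \cdot \#\{ky+Y: 0 \leq k \leq L\} \cdot \deg Y \leq 72D_{1}D_{2}.
$$
Here $\iota=0$ if $\partial$ is tangent to $Y$ and $\iota=1$ otherwise. The degree
is taken with respect to $D_{1}\ell_{1}+D_{2}\ell_{2}$.
\end{lemma}

\begin{proof}
This is a special case of Th\'eor\`eme~2.1 of \cite{Philippon}.
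\end{proof}

\section{Properties of Forms of Small Height}

Fix $0<\varepsilon<1$, $0<\theta \leq 1$ and an integer $s \geq 1$. Implied
constants may now depend on these too.

A {\it block} consists of $R_{1},R_{2},b_{1},b_{2}$ as in Theorem~\ref{thm:logs}
and a real number $w$. We put $h_{j}=\hh(R_{j})$ and require that
$$
\varepsilon X \leq H \leq X/\varepsilon, \qquad h_{1} \leq h_{2}, \qquad
2 \leq w \leq 2h_{1}.
$$
The {\it size} of the block is $\min\{w,\sqrt{X}/w\}$. Put
$e=\lceil \varepsilon X/w^{2} \rceil$. If the size is large, then
\begin{equation}
\label{eq:e}
\varepsilon X/w \leq ew \leq 2\varepsilon X/w.
\end{equation}
Also $b_{2} \neq 0$, since otherwise $H=h_{1}$ and $h_{2} \leq 1/\varepsilon$.

Choose $b_{1}',b_{2}' \in \cO$ with $b_{1}b_{1}'+b_{2}b_{2}'=1$ and
$|b_{j}'| \ll \max\{|b_{1}|,|b_{2}|\}$. Put
\begin{equation}
\label{eq:beta}
\beta=\begin{pmatrix} b_{2} & b_{1}' \\ -b_{1} & b_{2}' \end{pmatrix}, \qquad
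R'=b_{2}'R_{1}-b_{1}'R_{2}.
\end{equation}
Then $\det\beta=1$ and $\beta(R',R)=(R_{1},R_{2})$. The first column of $\beta$
parametrises the subgroup $E_{b}=\{b_{1}x_{1}+b_{2}x_{2}=O\}$. The projections of
$E_{b}$ to the two factors have degrees $|b_{2}|^{2}$ and $|b_{1}|^{2}$.

Now take $s$ blocks, distinguished by a first subscript $i$, and a large real
number $G$. Put
\begin{equation}
\label{eq:DT}
D_{ij}=\lfloor G/h_{ij} \rfloor, \qquad T_{i1}=\frac{\theta G}{w_{i}}, \qquad
T_{i2}=\frac{\theta G}{e_{i}w_{i}}.
\end{equation}
By \eqref{eq:e} and $w_{i} \leq 2h_{i1}$, we have
\begin{equation}
\label{eq:compare}
T_{i1} \gg D_{i1}, \qquad T_{i1}T_{i2} \gg D_{i1}D_{i2}.
\end{equation}
On $E^{2s}$ we use the block diagonal matrix formed from the $\beta_{i}$, with
derivations $\partial_{il}$. For a multi-index $\tau=(\tau_{il})$, put
$$
|\tau|_{i}=\tau_{i1}/T_{i1}+\tau_{i2}/T_{i2}, \qquad
\|\tau\|=|\tau|_{1}+\cdots+|\tau|_{s}.
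$$

In \eqref{eq:cost} we have $Q_{i1} \leq 2GH_{i}/X_{i} \ll G$ and
$Q_{i2} \ll GX_{i}$. Moreover $G/X_{i} \ll T_{i2} \ll G/\sqrt{X_{i}}$ and
$\sqrt{X_{i}} \geq w_{i}$. So the $i$-th block contributes
\begin{equation}
\label{eq:blockcost}
O\big(G(\log w_{i})/w_{i}\big)
\end{equation}
to $\cC$. The same holds if the degrees are doubled.

\begin{lemma}
\label{lem:product}
There is a number $\delta_{0}=\delta_{0}(E,K,\varepsilon,\theta,s)>0$ with the
following property. Suppose that the size of each block is large enough in terms
of $E,K,\varepsilon,\theta,s$ and the preceding blocks, and that $G$ is large
enough in terms of all these data. Let $\Psi$ be a form over $\Kb$ of multidegree
$(2D_{ij})$, not zero on $E^{2s}$, with $h(\Psi) \leq \delta_{0}G$. Let $\psi$ be
its local equation at $y=(R_{ij})$. Then $\partial^{\tau}\psi(y) \neq 0$ for some
$\tau$ with $\|\tau\|<1$.
\end{lemma}

\begin{proof}
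Suppose not, and put $\nu=2s$.

{\it Step 1: a component of high multiplicity.} For $0 \leq k \leq \nu$, let
$\fa_{k}$ be the ideal generated near $y$ by the $\partial^{\tau}\psi$ with
$\|\tau\| \leq k/(\nu+1)$. The zero sets of these $\nu+1$ ideals decrease, contain
$y$ and have dimension less than $\nu$. Hence two consecutive ones, say those of
$\fa_{k}$ and $\fa_{k+1}$, have a common irreducible component $V$ through $y$. Let
$\mu$ be the length of the scheme defined by $\fa_{k}$ along $V$.

Call a set $\Lambda$ of indices {\it transversal} to $V$ if the $\partial_{l}$ with
$l \in \Lambda$ form a basis of the normal space at the generic point of $V$. For
such a set, Taylor expansion in these directions identifies the completed local
ring at $V$ with a power series ring over $\Kb(V)$. The image of $\fa_{k}$ involves
no monomial with $\|\tau\| \leq 1/(\nu+1)$, because $\fa_{k+1}$ vanishes on $V$.
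Therefore
\begin{equation}
\label{eq:mult}
\mu \gg \prod_{l \in \Lambda}T_{l}.
\end{equation}
By Lemma~\ref{lem:deriv}(a), the forms $\Psi^{[\tau]}$ with
$\|\tau\| \leq k/(\nu+1)$ generate $\fa_{k}$ near $y$. So Lemma~\ref{lem:bezout}
gives
\begin{equation}
\label{eq:key}
\deg_{J}V\prod_{l \in \Lambda}T_{l} \ll \prod_{j \in J}D_{j}
\qquad (\#J=\codim V).
\end{equation}

{\it Step 2: $V$ is a product.} We claim that $V=V_{1} \times \cdots \times V_{s}$,
where each $V_{i}$ is $E^{2}$, $\{R_{i1}\} \times E$ or $\{(R_{i1},R_{i2})\}$. In
these three cases, let $J_{i}$ be $\emptyset$, $\{i1\}$ or $\{i1,i2\}$. Then $J_{i}$
is transversal to $V_{i}$, since $b_{i2} \neq 0$. By \eqref{eq:compare},
\begin{equation}
\label{eq:Ji}
\prod_{l \in J_{i}}T_{l} \gg \prod_{j \in J_{i}}D_{j}.
\end{equation}

We use descending induction on $i$. Suppose that
$V=U \times V_{i+1} \times \cdots \times V_{s}$, with $U \subset E^{2i}$ and the
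other factors as claimed. By \eqref{eq:Ji}, the inequality \eqref{eq:key} holds with
$U$ in place of $V$. Divide it by $G^{\codim U}$, and write $\ll_{i}$ when the
constant may also depend on the blocks before the $i$-th. For $\Lambda$ transversal
to $U$ and $\#J=\codim U$, we obtain
\begin{equation}
\label{eq:keyi}
\deg_{J}U\prod_{l:\,il \in \Lambda}\frac{T_{il}}{G}
\ll_{i} \prod_{j:\,ij \in J}\frac{1}{h_{ij}}.
\end{equation}

Let $U'$ be the projection of $U$ to the first $i-1$ blocks and let $V_{i}$ be its
projection to the $i$-th block. Put $p=\dim V_{i}$ and $q=\dim U-\dim U'$, so that
$q \leq p$. Any set transversal to $V_{i}$ has $2-p$ elements, and it can be
completed to a set transversal to $U$ by indices from earlier blocks. By extending
a transcendence basis of coordinates from $\Kb(U')$ to $\Kb(U)$, we also find a set
$J$ with $\deg_{J}U \geq 1$ that has exactly $2-q$ indices in the $i$-th block.

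If $p=2$ and $q<2$, then \eqref{eq:keyi} gives $h_{i1} \ll_{i} 1$. If $p=1$ and
$q=0$, it gives $X_{i} \ll_{i} e_{i}w_{i}$, so $w_{i} \ll_{i} 1$ by \eqref{eq:e}.
Both are impossible for a block of large size. Hence $p=q$ and $U=U' \times V_{i}$.

It remains to identify $V_{i}$ when it is a curve. Suppose that $\partial_{i1}$ is
tangent to $V_{i}$ at its generic point. Then $V_{i}$ is a translate of $E_{b_{i}}$.
Apply \eqref{eq:keyi} with $i2 \in \Lambda$, once with $i2 \in J$ and once with
$i1 \in J$. This gives $|b_{ij}|^{2}h_{ij} \ll_{i} e_{i}w_{i}$ for $j=1,2$. Thus
$\varepsilon X_{i} \leq H_{i} \ll_{i} X_{i}/w_{i}$, which is impossible. So we may
take $i1 \in \Lambda$. If the first projection of $V_{i}$ is not constant, we may
also take $i2 \in J$, and we find that $\sqrt{X_{i}} \leq h_{i2} \ll_{i} w_{i}$.
This is impossible too. Hence $V_{i}=\{R_{i1}\} \times E$, and the claim is proved.

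{\it Step 3: the height of $V$.} Put $J_{0}=\bigcup J_{i}$. Since
$V \neq E^{2s}$, the set $J_{0}$ contains an index $i1$. By \eqref{eq:mult} and
\eqref{eq:Ji}, we have $\mu \gg \prod_{j \in J_{0}}D_{j}$. By
\eqref{eq:blockcost}, we may assume that $\cC \leq \delta_{0}G$. The forms
$\Psi^{[\tau]}$ of Step~1 are $O(G^{\nu})$ in number. By
Lemma~\ref{lem:deriv}(b), their joint height is $O(\delta_{0}G)$. The second bound
of Lemma~\ref{lem:bezout}, with $J=J_{0} \setminus \{i1\}$, and \eqref{eq:coord}
now give
$$
G/2 \leq D_{i1}h_{i1} \ll \delta_{0}G.
$$
The implied constant does not depend on the blocks. So this is false for small
$\delta_{0}$.
\end{proof}

\section{Upper Bounds}

Besides Theorem~\ref{thm:logs}, we need a weaker bound that holds for every
modulus. It is of a standard type, but we include a proof of the exact form that
we use.

\begin{proposition}
\label{prop:crude}
Let $R_{1},R_{2} \in E(K)$, let $b_{1},b_{2} \in \cO$ generate the unit ideal and
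suppose that $R=b_{1}R_{1}+b_{2}R_{2}$ has infinite order. Let $\fm \neq O_{K}$
divide $R_{1}$ and $R_{2}$. Put $w=w(\fm)$ and $B=\max\{3,|b_{1}|,|b_{2}|\}$, and let
$h_{j} \geq \max\{1,w,\hh(R_{j})\}$. If $\fm^{e}$ divides $R$, then
$$
e \ll_{E,K} (\log B)^{4}h_{1}h_{2}/w^{2}.
$$
\end{proposition}

Together, the two bounds let us sum over primes with unequal exponents.

\begin{corollary}
\label{cor:sum}
For each $0<\varepsilon<1$ there is a number $c'=c'(E,K,\varepsilon)$ with the
following property. Let $R_{j}$, $b_{j}$, $R$, $X$ and $H$ be as in
Theorem~$\ref{thm:logs}$, with $\varepsilon X \leq H \leq X/\varepsilon$ and $R$ of
infinite order. If $c' \leq w \leq X^{1/3}$, then
$$
\sum \ord_{\fp}(R)w(\fp) \leq \varepsilon X/w,
$$
where the sum is over the good primes $\fp$ that divide $R_{1}$ and $R_{2}$ and have
$w(\fp) \geq w$.
\end{corollary}

\subsection{Proof of Theorem~\ref{thm:logs}}

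Suppose that the theorem fails for some $\varepsilon$. Letting $c \to \infty$ gives a
sequence of counterexamples. By symmetry we may assume that
$\hh(R_{1}) \leq \hh(R_{2})$ in each. By Lemma~\ref{lem:siegel}, all but finitely
many of them are blocks with $w=w(\fm)$, and their sizes tend to infinity. In each,
$\fm^{e}$ divides $R$ for $e=\lceil \varepsilon X/w^{2} \rceil$.

\subsubsection{Choice of parameters}

Put $s=\lceil 15000/\varepsilon \rceil$ and $\theta=\sqrt{\varepsilon/(6s)}$. Then
\begin{equation}
\label{eq:s}
3s\theta^{2}/\varepsilon=1/2, \qquad (s-1)\theta \geq 25.
\end{equation}
Let $\delta>0$ be small in terms of $E$, $K$ and $\varepsilon$. The implied
constants below depend only on $E$, $K$ and $\varepsilon$.

Give the finite-dimensional space $E(K) \otimes \bR$ the norm $|R|=\hh(R)^{1/2}$.
After passing to a subsequence, $R_{1}/|R_{1}|$ and $R_{2}/|R_{2}|$ converge. Choose
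$P_{1},P_{2} \in E(K)$ with $\hh(P_{j}) \geq 1/\delta$ such that $P_{j}/|P_{j}|$ is
within $1/(2\sqrt{s})$ of the $j$-th limit.

Now choose $s$ blocks successively from the sequence, so far out that
Lemma~\ref{lem:product} applies and $(\log w_{i})/w_{i} \leq \delta$. Let $q_{ij}$
be the integer nearest to $|R_{ij}|/|P_{j}|$. We can also ensure that
$q_{ij} \geq 1$ and
\begin{equation}
\label{eq:parallel}
\hh(R_{ij}-q_{ij}P_{j}) \leq h_{ij}/s, \qquad q_{ij}^{2}\hh(P_{j}) \leq 4h_{ij}.
\end{equation}
Write $P=(P_{1},P_{2})$ and $q_{i}=\operatorname{diag}(q_{i1},q_{i2})$. Finally take
$G$ large.

We work on $(E^{2})^{s+1}$, with coordinates $(x_{0},u_{1},\ldots,u_{s})$. The
degrees are $D_{0j}=\lfloor G/\hh(P_{j}) \rfloor$ in $x_{0}$ and the $D_{ij}$ of
\eqref{eq:DT} in $u_{i}$. Let $L$ be the corresponding line bundle. We use the
automorphism and the point
\begin{align*}
\gamma(x_{0},x_{1},\ldots,x_{s})
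&=(x_{0},\,\beta_{1}x_{1}-q_{1}x_{0},\ldots,\beta_{s}x_{s}-q_{s}x_{0}), \\
y'&=\gamma\big(P,(R_{1}',R^{(1)}),\ldots,(R_{s}',R^{(s)})\big).
\end{align*}
Here $R_{i}'$ and $R^{(i)}$ are the points $R'$ and $R$ of the $i$-th block, so
$\fm_{i}$ divides $R_{i}'$ and $\fm_{i}^{e_{i}}$ divides $R^{(i)}$. The coordinates
of $y'$ are the $P_{j}$ and the $R_{ij}-q_{ij}P_{j}$. By \eqref{eq:parallel},
\begin{equation}
\label{eq:height-y}
\sum_{i=0}^{s}\sum_{j=1}^{2}D_{ij}\hh(y_{ij}') \leq 4G.
\end{equation}

The two new derivations $\partial_{0j}$ have
$Q_{0j}=D_{0j}+\sum_{i \geq 1}q_{ij}^{2}D_{ij} \ll \delta G$. Put $T_{0j}=3Q_{0j}$.
With \eqref{eq:blockcost}, this gives $\cC \ll \delta G$. We keep the notation
$|\tau|_{i}$ and $\|\tau\|$ of Section~3, so these do not involve the $\tau_{0j}$.
The operators $F^{[\tau]}$ are those attached to $\gamma$ and $y'$.

\subsubsection{The auxiliary form}

For $1 \leq i \leq s$, let $Z_{i}=\{u_{i}=-q_{i}x_{0}\}$. This is the image of
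$\{x_{i}=O\}$ under $\gamma$. We seek a section $F$ of $L$ such that, for each $i$,
\begin{equation}
\label{eq:vanish}
\partial^{\tau}f=0 \text{ on } Z_{i}
\quad \text{for all $\tau$ supported in block $i$ with $|\tau|_{i}<1$}.
\end{equation}

Let $N=h^{0}(L)$. Impose these conditions one at a time, in an order compatible with
the partial order on $\tau$. Once the earlier ones hold, $\partial^{\tau}f$ defines a
section of $L|_{Z_{i}}$. So each $\tau$ lowers the dimension by at most
$h^{0}(L|_{Z_{i}})$. Parametrise $Z_{i}$ by the coordinates other than $u_{i}$. By
\eqref{eq:parallel},
$$
\frac{h^{0}(L|_{Z_{i}})}{N}
=\prod_{j=1}^{2}\frac{D_{0j}+q_{ij}^{2}D_{ij}}{3D_{0j}D_{ij}}
\leq (1+o(1))\prod_{j=1}^{2}\frac{5h_{ij}}{3G} \leq \frac{3X_{i}}{G^{2}}
$$
as $G \to \infty$. For each $i$, the number of $\tau$ is at most
$T_{i1}T_{i2} \leq \theta^{2}G^{2}/(\varepsilon X_{i})$. By \eqref{eq:s}, the
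solutions of \eqref{eq:vanish} form a $K$-vector space of dimension at least $N/2$.

Since $Z_{i}$ maps onto every factor $E$, the form $\lambda(x,0)$ of
Lemma~\ref{lem:deriv} does not vanish identically on $Z_{i}$. So \eqref{eq:vanish} is
equivalent to $F^{[\tau]}(\zeta)=0$ for the same $\tau$ and all torsion points
$\zeta \in Z_{i}(\Kb)$. Torsion points have bounded height. So, in a basis of
monomials, these linear forms have height $O(\cC)$ by Lemma~\ref{lem:deriv}(b).
Lemma~\ref{lem:BV} gives a non-zero solution with
$$
h(F) \ll \delta G.
$$

\subsubsection{A non-zero derivative}

Choose a torsion point $\zeta \in E^{2}(\Kb)$ such that $F(\zeta,\cdot)$ is not zero
on $E^{2s}$. Substitute $x_{0}=\zeta$ and $u_{i}=x_{i}-q_{i}\zeta$ in $F$, using
addition laws that are valid for generic $x_{i}$. We obtain a form $\Psi$ of
multidegree $(2D_{ij})$, not zero on $E^{2s}$, with $h(\Psi) \ll \delta G$. As
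$\delta$ is small, Lemma~\ref{lem:product} applies to $\Psi$.

It follows that there is a multi-index $\tau'$, supported in the blocks
$1,\ldots,s$ and with $\|\tau'\|<1$, such that $\partial^{\tau'}f$ does not vanish
identically on the surface
$$
Y=\{u_{i}=(R_{i1},R_{i2})-q_{i}x_{0} \text{ for } 1 \leq i \leq s\}.
$$
Take $\tau'$ minimal. Then $\partial^{\tau'}f$ defines a non-zero section of
$L|_{Y}$. The surface $Y$ contains $y'$. The coordinate $x_{0}$ identifies it with
$E^{2}$, and identifies the $\partial_{0j}$ with the coordinate derivations. The
bundle $L|_{Y}$ is an external product of bundles of degrees $T_{01}$ and $T_{02}$.
So our section has a non-zero derivative at $y'$ of orders at most $T_{01}$ and
$T_{02}$ in the two variables. Passing to a minimal multi-index and using
Lemma~\ref{lem:deriv}(a), we find $\tau$ with
\begin{equation}
\label{eq:nonzero}
F^{[\tau]}(y') \neq 0, \qquad \|\tau\|<1, \qquad \tau_{0j} \leq T_{0j}.
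\end{equation}

\subsubsection{The product formula}

Let $\fp$ be good and let $I=\{i: \fp \mid \fm_{i}\}$. Scale $F$ and the coordinates
of $y'$ to be $\fp$-integral and primitive. Let $y^{*}$ be obtained from the
definition of $y'$ by replacing $(R_{i}',R^{(i)})$ with $(O,O)$ for $i \in I$. Then
$y'=y^{*}+\gamma(\eta)$, where $\eta$ is supported in the blocks $i \in I$ and
$$
\ord_{\fp}(\eta_{i1}) \geq \ord_{\fp}(\fm_{i}), \qquad
\ord_{\fp}(\eta_{i2}) \geq e_{i}\ord_{\fp}(\fm_{i}).
$$

For $i \in I$, the point $y^{*}$ lies on $Z_{i}$, which is given there by
$t_{i1}=t_{i2}=0$. By \eqref{eq:vanish}, every monomial $t^{k}$ occurring in $f^{*}$
has $|k|_{i} \geq 1$ for all $i \in I$. Since $k_{i1}+e_{i}k_{i2}=T_{i1}|k|_{i}$,
Lemma~\ref{lem:deriv}(c) gives
$$
\ord_{\fp}F^{[\tau]}(y') \geq
\sum_{i=1}^{s}\ord_{\fp}(\fm_{i})\,T_{i1}\,(1-|\tau|_{i}).
$$
Multiply by $w(\fp)$ and sum over $\fp$. As $w_{i}T_{i1}=\theta G$, the total is at
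least $(s-1)\theta G$.

At the other places we use Lemma~\ref{lem:deriv}(b). The product formula, with
\eqref{eq:s}, \eqref{eq:height-y} and \eqref{eq:nonzero}, yields
$$
25G \leq (s-1)\theta G \leq h(F)+O(\cC)+2\sum_{i,j}D_{ij}h(y_{ij}')
\leq 24G+O(\delta G).
$$
This is false for small $\delta$, and the theorem follows.
\hfill $\square$

\subsection{Proof of Proposition~\ref{prop:crude}}

Let $C \geq 80$ be large in terms of $E$ and $K$. Put
$$
L=\lceil C\log B \rceil, \quad G=CL^{2}h_{1}h_{2}/w, \quad
D_{j}=\lceil G/h_{j} \rceil,
$$
and let $N=9D_{1}D_{2}$ and $T=\lceil 9N/L \rceil$. Then
$$
D_{j} \geq CL^{2}, \qquad D_{1}+D_{2} \leq T \leq 10N/L \leq N/8, \qquad
L^{2}G \leq Nw/C.
$$

Let $\beta$ and $R'$ be as in \eqref{eq:beta} and put $y=(R_{1},R_{2})$. Form the
matrix with entries $F^{[(\tau,0)]}(ky)$, using the operators attached to $\beta$ and
$ky$. Its rows are indexed by $0 \leq k \leq 2L$ and $0 \leq \tau \leq 2T$. Its
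columns are indexed by the $N$ monomials $F$ of a basis in bidegree $(D_{1},D_{2})$.
We distinguish two cases.

{\it Case 1.} Assume that the rank is less than $N$. Then Lemma~\ref{lem:philippon}
applies to the derivation tangent to $E_{b}$, and its right-hand side is $8N$. Both
$(T+1)(L+1)$ and $(T+1)\min D_{j}$ exceed $8N$, so $Y=E_{b}$. Since
$$
\deg E_{b}=3\left(D_{1}|b_{2}|^{2}+D_{2}|b_{1}|^{2}\right)
\geq \frac{3G}{h_{1}h_{2}}\max_{j}|b_{j}|^{2}h_{j},
$$
we obtain $\hh(R) \leq 4\max_{j}|b_{j}|^{2}h_{j} \ll G$. By Lemma~\ref{lem:siegel},
$ew \ll G$, which is enough.

{\it Case 2.} Assume that there is a non-zero $N \times N$ minor $\Omega$. Since
$N \ll C^{2}L^{4}h_{1}h_{2}/w^{2}$, we may suppose that $e \geq N/4$.

Let $\fp \mid \fm$ and $o=\ord_{\fp}(\fm)$. As $ky=\beta(kR',kR)$, we can apply
Lemma~\ref{lem:deriv}(c) with $y^{*}=O$, $\ord_{\fp}(\eta_{1}) \geq o$ and
$\ord_{\fp}(\eta_{2}) \geq eo$. The series $f^{*}$ do not depend on $k$. Their terms
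$t_{1}^{a}t_{2}^{a'}$ with $a' \geq 1$ or $a \geq N/2$ contribute quantities of order
at least $oN/4$ to the entries. So, modulo $\fp^{\lceil oN/4 \rceil}$, all rows lie
in a module generated by $\lceil N/2 \rceil$ vectors. Hence
$\ord_{\fp}(\Omega) \geq \lfloor N/2 \rfloor oN/4 \geq oN^{2}/10$.

Now use Lemma~\ref{lem:deriv}(b) with $(T_{1},T_{2})=(2T,1)$, for which
$\cC \ll T\log B$. The product formula gives
$$
N^{2}w/10 \ll N\left(T\log B+L^{2}G+\log N\right) \ll N^{2}(1+w)/C,
$$
with constants independent of $C$. Since $w \geq (\log 2)/[K:\bQ]$, this is false
for large $C$.
\hfill $\square$

\subsection{Proof of Corollary~\ref{cor:sum}}

For $e \geq 1$, let $\fm_{e}$ be the product of those primes in the sum that have
$\ord_{\fp}(R) \geq e$, and put $w_{e}=w(\fm_{e})$. The sum equals $\sum_{e}w_{e}$,
and each non-zero $w_{e}$ is at least $w$. Put $\varepsilon'=\varepsilon/3$ and
$c=c(E,K,\varepsilon')$, and take $c' \geq c$.

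If $0<w_{e} \leq \sqrt{X}/c$, then Theorem~\ref{thm:logs} gives
$w_{e} \leq \sqrt{\varepsilon'X/e}$ and $e \leq \varepsilon'X/w^{2}$. These $e$
contribute at most $2\varepsilon'X/w$.

Suppose that $w_{e}>\sqrt{X}/c$. By Lemma~\ref{lem:siegel}, $w_{e} \leq 2\hh(R_{j})$
for $j=1,2$, so $w_{e} \leq 2\sqrt{X}$. Proposition~\ref{prop:crude} applies with
$h_{j}=2\hh(R_{j})$ and $B^{2} \ll X$, and it gives $e \ll (\log X)^{4}$. These $e$
contribute $O(\sqrt{X}(\log X)^{4})$. This is at most $\varepsilon'X/w$ when $c'$ is
large.
\hfill $\square$

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:shift}}

\subsection{Logarithmically many pairs}

\begin{lemma}
\label{lem:pairs}
Let $P,Q \in E(K)$, with $P$ of infinite order. Let $A \geq 1$ and let $S$ be a finite
set of primes. The following holds for every $a \in \cO$ with $|a|$ large enough.

Put $R=aP+Q$. Consider at most $A\log|a|$ pairs $(R_{1},R_{2})$ in $E(K)^{2}$.
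Suppose that each pair satisfies $R=b_{1}R_{1}+b_{2}R_{2}$ for some $b_{1},b_{2}$
generating the unit ideal, and that the numbers $X$ and $H$ of \eqref{eq:XH} lie
between $|a|^{2}/A$ and $A|a|^{2}$. Then some good prime outside $S$ divides $R$ but
does not divide both members of any of the pairs.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:siegel}, the sum of $\ord_{\fp}(R)w(\fp)$ over the good primes
outside $S$ is asymptotic to $|a|^{2}\hh(P)$.

First let $\Nm\fp \leq |a|^{1/5}$, and let $M \ll \Nm\fp$ be the number of points of
$E$ modulo $\fp$. Apply Proposition~\ref{prop:crude} to $MP$ and $MQ$, with
$(b_{1},b_{2})=(a,1)$ and $\fm=\fp$. This gives
$$
\ord_{\fp}(R)w(\fp) \leq \ord_{\fp}(MR)w(\fp) \ll (\log|a|)^{4}(\Nm\fp)^{4}.
$$
So these primes contribute $O(|a|(\log|a|)^{4})$ in total.

Every other prime has $w(\fp) \geq w=(\log|a|)/(5[K:\bQ])$. Fix
$0<\varepsilon<A^{-2}$. By Corollary~\ref{cor:sum}, those that divide both members of
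some pair contribute at most
$$
A\log|a| \cdot \varepsilon A|a|^{2}/w=5[K:\bQ]A^{2}\varepsilon|a|^{2}.
$$
This is less than $|a|^{2}\hh(P)/2$ if $\varepsilon$ is small enough, and the lemma
follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We may replace $K$ by a finite extension, because a prime below a primitive divisor
is a primitive divisor. The map $\varphi$ has degree $d=\deg f \geq 2$, so it has a
fixed point. Taking this as the origin, we may assume that $\varphi=\alpha \in \cO$,
with $|\alpha|^{2}=d$. Choose $P$ with $\pi(P)=x_{0}$. It has infinite order, and our
sequence is $u_{n}=u(\alpha^{n}P)$, where $u=g \circ \pi$.

Let $\cZ$ be the set of zeros of $u$. We may assume that $u$, $P$ and the points of
$\cZ$ are defined over $K$. The set $\bigcup_{r \geq 0}\alpha^{-r}(\cZ)$ is infinite
and has bounded height. The set $\bigcup_{k \geq 0}\alpha^{k}(\cZ)$ lies in $E(K)$, so
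it has only finitely many points of bounded height. We can therefore choose $Q'$ in
the first set but not in the second. Let $r \geq 1$ be minimal with
$\alpha^{r}Q' \in \cZ$, and enlarge $K$ so that $Q' \in E(K)$.

There is a finite set $S$, containing the divisors of $\Delta$, such that for
$\fp \notin S$ and $u_{m} \neq 0,\infty$,
\begin{equation}
\label{eq:zeros}
\ord_{\fp}(u_{m})>0 \iff
\fp \text{ divides } \alpha^{m}P-Q \text{ for some } Q \in \cZ.
\end{equation}
Indeed, it suffices that the divisor of $u$ have no vertical components outside $S$,
and that the zeros and poles of $u$ stay distinct modulo each $\fp \notin S$.

Let $n$ be large. Put $N=n-r$ and $R=\alpha^{N}P-Q'$. By \eqref{eq:zeros}, every
$\fp \notin S$ that divides $R$ has $\ord_{\fp}(u_{n})>0$. Suppose that such a prime
is not primitive. Then it divides a non-zero point $R_{1}=\alpha^{m}P-Q$, with $m<n$
and $Q \in \cZ$.

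If $m \geq N$, then $\fp$ divides $\alpha^{m-N}Q'-Q$. Since $m-N<r$, this is one of
finitely many non-zero points. We add their prime divisors to $S$.

If $m<N$, put $k=N-m$ and $R_{2}=\alpha^{k}Q-Q'$. Then
$$
R=\alpha^{k}R_{1}+R_{2},
$$
so $\fp$ divides $R_{2}$. By the choice of $Q'$, we have $R_{2} \neq O$. Fix a large
constant $m_{0}$. If $Q$ is torsion, or if $\min\{m,k\} \leq m_{0}$, then $R_{1}$ or
$R_{2}$ lies in a finite set of non-zero points that is independent of $n$. We add
their prime divisors to $S$ as well.

In all the remaining cases, $\hh(R_{1}) \asymp d^{m}$ and $\hh(R_{2}) \asymp d^{k}$.
With $(b_{1},b_{2})=(\alpha^{k},1)$, we get $X \asymp H \asymp d^{N}=|\alpha^{N}|^{2}$.
There are at most $N\#\cZ \ll \log|\alpha^{N}|$ such pairs. Lemma~\ref{lem:pairs},
with $a=\alpha^{N}$ and $-Q'$ in place of $Q$, gives a prime $\fp \notin S$ that
divides $R$ and does not divide both members of any pair. It is a primitive divisor
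of $u_{n}$.
\hfill $\square$

\subsection{Proof of Theorem~\ref{thm:shift}}

Put $R=nP+Q$. For $m \in M$, choose a multiple $k$ of $n-m$ with
$n/2 \leq k \leq n$. The points $R$ and $kP$ generate a sublattice of index $k$ in
$\bZ P+\bZ Q$. Let $R_{1},R_{2}$ be a basis of this sublattice that is reduced for
$\hh$. A good prime dividing $R$ and $mP+Q$ divides $kP$, and so it divides $R_{1}$
and $R_{2}$.

The angle between $R_{1}$ and $R_{2}$ lies in $[\pi/3,2\pi/3]$. Hence
$X \asymp k^{2} \asymp n^{2}$. Write $R=b_{1}R_{1}+b_{2}R_{2}$. The integers $b_{1}$
and $b_{2}$ are coprime, because $R$ is primitive in $\bZ P+\bZ Q$. The bound on the
angle also gives $H \asymp \hh(R) \asymp n^{2}$. The theorem now follows from
Lemma~\ref{lem:pairs} with $a=n$.
\hfill $\square$

\bibliographystyle{amsplain}

\begin{thebibliography}{99}

\bibitem{BHV}
Y. Bilu, G. Hanrot, P. Voutier,
\emph{Existence of primitive divisors of Lucas and Lehmer numbers},
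J. reine angew. Math. 539 (2001), 75--122.

\bibitem{BV}
E. Bombieri, J. Vaaler,
\emph{On Siegel's lemma},
Invent. Math. 73 (1983), 11--32.

\bibitem{BL}
W. Bosma, H. W. Lenstra, Jr.,
\emph{Complete systems of two addition laws for elliptic curves},
J. Number Theory 53 (1995), 229--240.

\bibitem{Bugeaud}
Y. Bugeaud,
\emph{Linear forms in two $m$-adic logarithms and applications to Diophantine problems},
Compositio Math. 132 (2002), 137--158.

\bibitem{CLT}
A. Chambert-Loir, A. Thuillier,
\emph{Mesures de Mahler et \'equidistribution logarithmique},
Ann. Inst. Fourier 59 (2009), 977--1014.

\bibitem{CH}
J. Cheon, S. Hahn,
\emph{The orders of the reductions of a point in the Mordell--Weil group of an elliptic curve},
Acta Arith. 88 (1999), 219--222.

\bibitem{GCD}
\emph{A classical proof of Vojta's conjecture for blowups of abelian surfaces and
Silverman's GCD conjecture for elliptic divisibility sequences},
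preprint, arXiv:2612.27652 (2026).

\bibitem{DH}
S. David, N. Hirata-Kohno,
\emph{Linear forms in elliptic logarithms},
J. reine angew. Math. 628 (2009), 37--89.

\bibitem{EMW}
G. Everest, G. Mclaren, T. Ward,
\emph{Primitive divisors of elliptic divisibility sequences},
J. Number Theory 118 (2006), 71--89.

\bibitem{Faltings}
G. Faltings,
\emph{Diophantine approximation on abelian varieties},
Ann. of Math. (2) 133 (1991), 549--576.

\bibitem{GNT}
C. Gratton, K. Nguyen, T. J. Tucker,
\emph{ABC implies primitive prime divisors in arithmetic dynamics},
Bull. London Math. Soc. 45 (2013), 1194--1208.

\bibitem{Ingram}
P. Ingram,
\emph{Elliptic divisibility sequences over certain curves},
J. Number Theory 123 (2007), 473--486.

\bibitem{IS}
P. Ingram, J.~H. Silverman,
\emph{Primitive divisors in arithmetic dynamics},
Math. Proc. Cambridge Philos. Soc. 146 (2009), 289--302.

\bibitem{Laurent}
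M. Laurent,
\emph{Linear forms in two logarithms and interpolation determinants},
Acta Arith. 66 (1994), 181--199.

\bibitem{Philippon}
P. Philippon,
\emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs},
Bull. Soc. Math. France 114 (1986), 355--383; errata, 115 (1987), 397--398.

\bibitem{RU}
G. R\'emond, F. Urfels,
\emph{Approximation diophantienne de logarithmes elliptiques $p$-adiques},
J. Number Theory 57 (1996), 133--169.

\bibitem{AEC}
J.~H. Silverman,
\emph{The Arithmetic of Elliptic Curves},
Graduate Texts in Math. 106, Springer-Verlag, New York, 1986.

\bibitem{Silv-W}
J.~H. Silverman,
\emph{Wieferich's criterion and the abc-conjecture},
J. Number Theory 30 (1988), 226--237.

\bibitem{Silv-G}
J.~H. Silverman,
\emph{Generalized greatest common divisors, divisibility sequences, and Vojta's
conjecture for blowups},
Monatsh. Math. 145 (2005), 333--350.

\bibitem{Verzobio}
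M. Verzobio,
\emph{Primitive divisors of sequences associated to elliptic curves with complex
multiplication},
Res. Number Theory 7 (2021); arXiv:2010.10175.

\bibitem{Vojta}
P. Vojta,
\emph{Siegel's theorem in the compact case},
Ann. of Math. (2) 133 (1991), 509--548.

\bibitem{VY}
P. Voutier, M. Yabuta,
\emph{Primitive divisors of certain elliptic divisibility sequences},
Acta Arith. 151 (2012), 165--190.

\bibitem{Zhang}
S. Zhang,
\emph{Small points and adelic metrics},
J. Algebraic Geom. 4 (1995), 281--300.

\bibitem{Zsigmondy}
K. Zsigmondy,
\emph{Zur Theorie der Potenzreste},
Monatsh. Math. 3 (1892), 265--284.

\end{thebibliography}

\end{document}
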